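\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tK}{\widetilde K}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}

\begin{document}
\title{Monotonicity of the speed of once-reinforced random walk on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In once-reinforced random walk, an edge has conductance $\eps=1/a$ until it is first crossed, and conductance $1$ afterwards. On the $d$-ary tree, Durrett, Kesten and Limic showed that this walk has positive speed. We prove that the speed is strictly decreasing in $a\in[1,\infty)$ for every $d\ge2$. We also show that it decays exponentially as $a\to\infty$, and we compute the rate. The proofs rest on a formula for the speed, obtained from regeneration times and indirect escape probabilities, and on a derivative estimate which is uniform in $\eps$.
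\end{abstract}

{\bf Keywords:} Once-reinforced random walk, speed, regeneration times, total positivity

\smallskip
{\bf MSC 2020:} 60K35, 60K37, 60E15

\section{Introduction}

Once-reinforced random walk, introduced by Davis \cite{Dav}, is one of the simplest self-interacting processes. The walk prefers edges that it has already crossed to new ones by a fixed factor $a\ge1$. Durrett, Kesten and Limic \cite{DKL} proved that on the $d$-ary tree it is transient for every $a$, has a positive speed $v(a)\le d/(d+a)$ and satisfies an invariance principle. Lower bounds for the speed were given in \cite{CS}, and transience on more general trees was studied in \cite{Col,CKS}.

Stronger reinforcement should make the walk slower. The question whether $v$ is decreasing goes back to \cite{DKL}. The difficulty is that two walks with different parameters soon have different ranges, and then move in different environments. The closest earlier result known to us is due to Collevecchio, Holmes and Kious \cite{CHK}. They also allow a bias, and they prove monotonicity when the unreinforced walk has high speed and the reinforcement is small. For the unbiased walk, this means large $d$ and $a$ close to $1$.

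We prove strict monotonicity for all $d\ge2$ and all $a\ge1$. We also find the order of the slowdown, which is $v(a)=\exp(-\gamma_d a+o(a))$ with an explicit $\gamma_d>0$.

Our starting point is the analysis by Glatzel and Nagel \cite{GN} of random walks on trees in which some edges have a small conductance $\eps$. They regenerate at edges of conductance $1$. To obtain estimates uniform in $\eps$, they delete the descendants of a vertex, ask whether the walk can still escape through a side branch, and count the vertices of a generation for which this \emph{indirect escape} is unlikely. We use the same scheme with the uncrossed edges as $\eps$-edges. When the count is indexed by the time spent at the vertex, it satisfies an exact linear recursion, whose principal eigenfunction determines the speed. Total positivity then controls the derivative of this eigenfunction in $a$.

A related problem is the monotonicity in the bias for random walk on Galton-Watson trees, posed in \cite{LPP97}; see \cite{BFS,MK,Sch}. Our formula for the speed is a counterpart of A\"id\'ekon's formula \cite{Aid} for that model. We also use Rubin's construction \cite{Dav}, as applied to trees in \cite{Col,CKS}. The description of local times by a branching Markov chain appears, for excited random walk, in \cite{BS}.

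Section 2 contains the model and the two theorems. In Section 3 we set up the regeneration structure and state the auxiliary results, which are proven in Section 4. The theorems are proven in Sections 5 and 6.

\section{Model and Results}

Fix $d\ge2$ and let $T$ be the tree with root $o$ in which every vertex has $d$ children. We write $w^*$ for the parent and $|w|$ for the generation of a vertex $w$. We attach a parent $o^*$ to the root and regard the edge $(o,o^*)$ as already crossed. Changes at the root only affect the walk before its first regeneration, and so they do not change the speed.

Let $a\ge1$ and $\eps=1/a$. At any time, crossed edges have conductance $1$ and all other edges have conductance $\eps$. The walk $(X_n)_{n\ge0}$ starts at $o$ and chooses an adjacent edge with probability proportional to its current conductance. By \cite{DKL} it is transient, and
\[
v(a)=\lim_{n\to\infty}\frac{|X_n|}{n}
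\]
exists almost surely and is a positive constant. For simple random walk, $v(1)=(d-1)/(d+1)$.

\begin{thm}\label{thm:mono}
For every $d\ge2$, the speed $v$ is strictly decreasing on $[1,\infty)$. It is continuously differentiable on $(1,\infty)$, where
\[
\frac{\mathrm d}{\mathrm da}\,\frac1{v(a)}\ge\frac{2}{(d-1)a^2}.
\]
\end{thm}

The second theorem concerns $\eps\to0$. For $t>0$, let $\xi(t)=t^{-2}\log\frac{1+t}{d}$. This function increases up to its maximum $y_*=\xi(t_*)$ and then decreases. Here $t_*>d-1$ is the unique positive solution of $2\log\frac{1+t}d=\frac t{1+t}$.

\begin{thm}\label{thm:rate}
For every $d\ge2$,
\[
\lim_{a\to\infty}\frac{\log v(a)}a=-\gamma_d,\qquad\text{where}\quad
\gamma_d=\frac1{1+t_*}-\log\frac{d\,t_*}{(d-1)(1+t_*)}>0 .
\]
\end{thm}

\begin{remark}
On the binary tree, $t_*\approx1.75$ and $\gamma_2\approx0.12$. We do not treat $a<1$, biased walks or random trees. The assumption $a\ge1$ enters through the factorization \eqref{factor}, and the regularity of the tree gives the log-concavity of the weight $\kappa$ defined below.
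\end{remark}

From now on $a>1$. Unless stated otherwise, constants $c,C>0$ may depend on $d$ and $a$. Integrals without limits are over $(0,\infty)$. In the proofs, ``increasing'' and ``decreasing'' are meant in the weak sense.

\section{Regeneration structure}

Let $T(w)$ be the subtree formed by $w$ and its descendants, and let $T^*(w)$ be $T(w)$ together with $w^*$. When the walk first arrives at $w$, the edge behind it has conductance $1$ and all edges of $T(w)$ have conductance $\eps$. It therefore faces the same situation as at time $0$. If it never goes back, its past has no further influence.

\begin{definition}
A time $n\ge1$ is a \emph{regeneration time} if $X_n$ has not been visited before and its parent is not visited afterwards. These times are denoted by $\tau_1<\tau_2<\dots$ We let $\eta_*$ be the hitting time of $o^*$ and set $\beta=\p(\eta_*=\infty)>0$ and $\bar\p=\p(\,\cdot\mid\eta_*=\infty)$.
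\end{definition}

By the standard regeneration argument \cite{LPP96,DKL}, all $\tau_k$ are finite. The pieces of the path between consecutive regenerations, seen from their starting points, are i.i.d.\ with the law of $(X_n)_{n\le\tau_1}$ under $\bar\p$. Under $\bar\p$, the initial piece belongs to this i.i.d.\ sequence as well.

To compute escape probabilities, we run the walk in continuous time, with jump rates equal to the conductances. Attach to each vertex $w$ three independent clocks:
\begin{itemize}
\item an exponential variable $G_w$ with mean $a$;
\item the partial sums $\Gamma_w(n)$, $n\ge0$, of standard exponential variables, with $\Gamma_w(0)=0$;
\item a Poisson process $N_w$ with rate $1$.
\end{itemize}
For $w\ne o$, the walk jumps from $w^*$ to $w$ when its local time at $w^*$ reaches one of the values $G_w+\Gamma_w(n)$. It jumps from any $w\in T$ to $w^*$ when its local time at $w$ reaches a point of $N_w$. The same clocks define a walk on every subtree. This walk agrees with the trace of the original one for as long as that trace continues.

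Let $M_w$ be the total local time at $w$ of the walk on $T(w)$ started at $w$. Let $Z_w$ be the total local time at $w^*$ of the walk on $T^*(w)$ started at $w^*$. Both are finite by transience. The second walk returns from $w$ to $w^*$ exactly $N_w(M_w)$ times. The first walk leaves $w$ for good as soon as it is lost below one of the children. Hence
\begin{equation}\label{rde}
Z_w=G_w+\Gamma_w(N_w(M_w)),\qquad M_w=\min_{w'\text{ child of }w}Z_{w'} .
\end{equation}
We drop the index for generic copies and write $Y_x=G+\Gamma(N(x))$, so that $Z=Y_M$. Put
\[
q(z)=\p(Z>z),\qquad F=q^d,\qquad \kappa=dq^{d-1},\qquad h=-\kappa'/\kappa .
\]
If $f_Z$ and $f$ are the densities of $Z$ and $M$, then $f=-F'=\kappa f_Z$ and $h=(d-1)f_Z/q$. On the space $C_b$ of bounded continuous functions on $[0,\infty)$, define
\begin{align*}
Q\psi(x)&=\E\ps```

I'll continue with the complete paper in a single block below, since the block above broke off mid-formula.

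```latex
\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tK}{\widetilde K}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}

\begin{document}
\title{Monotonicity of the speed of once-reinforced random walk on regular trees}
\author{}
\maketitle

\begin{abstract}
In once-reinforced random walk, an edge has conductance $\eps=1/a$ until it is first crossed, and conductance $1$ afterwards. On the $d$-ary tree, Durrett, Kesten and Limic showed that this walk has positive speed. We prove that the speed is strictly decreasing in $a\in[1,\infty)$ for every $d\ge2$. We also show that it decays exponentially as $a\to\infty$, and we compute the rate. The proofs rest on a formula for the speed, obtained from regeneration times and indirect escape probabilities, and on a derivative estimate which is uniform in $\eps$.
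\end{abstract}

{\bf Keywords:} Once-reinforced random walk, speed, regeneration times, total positivity

\smallskip
{\bf MSC 2020:} 60K35, 60K37, 60E15

\section{Introduction}

Once-reinforced random walk, introduced by Davis \cite{Dav}, is one of the simplest self-interacting processes. The walk prefers edges that it has already crossed to new ones by a fixed factor $a\ge1$. Durrett, Kesten and Limic \cite{DKL} proved that on the $d$-ary tree it is transient for every $a$, has a positive speed $v(a)\le d/(d+a)$ and satisfies an invariance principle. Lower bounds for the speed were given in \cite{CS}, and transience on more general trees was studied in \cite{Col,CKS}.

Stronger reinforcement should make the walk slower. The question whether $v$ is decreasing goes back to \cite{DKL}. The difficulty is that two walks with different parameters soon have different ranges, and then move in different environments. The closest earlier result known to us is due to Collevecchio, Holmes and Kious \cite{CHK}. They also allow a bias, and they prove monotonicity when the unreinforced walk has high speed and the reinforcement is small. For the unbiased walk, this means large $d$ and $a$ close to $1$.

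We prove strict monotonicity for all $d\ge2$ and all $a\ge1$. We also find the order of the slowdown, which is $v(a)=\exp(-\gamma_d a+o(a))$ with an explicit $\gamma_d>0$.

Our starting point is the analysis by Glatzel and Nagel \cite{GN} of random walks on trees in which some edges have a small conductance $\eps$. They regenerate at edges of conductance $1$. To obtain estimates uniform in $\eps$, they delete the descendants of a vertex, ask whether the walk can still escape through a side branch, and count the vertices of a generation for which this \emph{indirect escape} is unlikely. We use the same scheme with the uncrossed edges as $\eps$-edges. When the count is indexed by the time spent at the vertex, it satisfies an exact linear recursion, whose principal eigenfunction determines the speed. Total positivity then controls the derivative of this eigenfunction in $a$.

A related problem is the monotonicity in the bias for random walk on Galton-Watson trees, posed in \cite{LPP97}; see \cite{BFS,MK,Sch}. Our formula for the speed is a counterpart of A\"id\'ekon's formula \cite{Aid} for that model. We also use Rubin's construction \cite{Dav}, as applied to trees in \cite{Col,CKS}. The description of local times by a branching Markov chain appears, for excited random walk, in \cite{BS}.

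Section 2 contains the model and the two theorems. In Section 3 we set up the regeneration structure and state the auxiliary results, which are proven in Section 4. The theorems are proven in Sections 5 and 6.

\section{Model and Results}

Fix $d\ge2$ and let $T$ be the tree with root $o$ in which every vertex has $d$ children. We write $w^*$ for the parent and $|w|$ for the generation of a vertex $w$. We attach a parent $o^*$ to the root and regard the edge $(o,o^*)$ as already crossed. Changes at the root only affect the walk before its first regeneration, and so they do not change the speed.

Let $a\ge1$ and $\eps=1/a$. At any time, crossed edges have conductance $1$ and all other edges have conductance $\eps$. The walk $(X_n)_{n\ge0}$ starts at $o$ and chooses an adjacent edge with probability proportional to its current conductance. By \cite{DKL} it is transient, and
\[
v(a)=\lim_{n\to\infty}\frac{|X_n|}{n}
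\]
exists almost surely and is a positive constant. For simple random walk, $v(1)=(d-1)/(d+1)$.

\begin{thm}\label{thm:mono}
For every $d\ge2$, the speed $v$ is strictly decreasing on $[1,\infty)$. It is continuously differentiable on $(1,\infty)$, where
\[
\frac{\mathrm d}{\mathrm da}\,\frac1{v(a)}\ge\frac{2}{(d-1)a^2}.
\]
\end{thm}

The second theorem concerns $\eps\to0$. For $t>0$, let $\xi(t)=t^{-2}\log\frac{1+t}{d}$. This function increases up to its maximum $y_*=\xi(t_*)$ and then decreases. Here $t_*>d-1$ is the unique positive solution of $2\log\frac{1+t}d=\frac t{1+t}$.

\begin{thm}\label{thm:rate}
For every $d\ge2$,
\[
\lim_{a\to\infty}\frac{\log v(a)}a=-\gamma_d,\qquad\text{where}\quad
\gamma_d=\frac1{1+t_*}-\log\frac{d\,t_*}{(d-1)(1+t_*)}>0 .
\]
\end{thm}

\begin{remark}
On the binary tree, $t_*\approx1.75$ and $\gamma_2\approx0.12$. We do not treat $a<1$, biased walks or random trees. The assumption $a\ge1$ is needed for the factorization \eqref{factor}, and the regularity of the tree gives the log-concavity of the weight $\kappa$ defined below.
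\end{remark}

From now on $a>1$. Unless stated otherwise, constants $c,C>0$ may depend on $d$ and $a$. Integrals without limits are over $(0,\infty)$. In the proofs, ``increasing'' and ``decreasing'' are meant in the weak sense.

\section{Regeneration structure}

Let $T(w)$ be the subtree formed by $w$ and its descendants, and let $T^*(w)$ be $T(w)$ together with $w^*$. When the walk first arrives at $w$, the edge behind it has conductance $1$ and all edges of $T(w)$ have conductance $\eps$. It therefore faces the same situation as at time $0$. If it never goes back, its past has no further influence.

\begin{definition}
A time $n\ge1$ is a \emph{regeneration time} if $X_n\in T$ has not been visited before and its parent is not visited afterwards. These times are denoted by $\tau_1<\tau_2<\dots$ We let $\eta_*$ be the hitting time of $o^*$ and set $\beta=\p(\eta_*=\infty)>0$ and $\bar\p=\p(\,\cdot\mid\eta_*=\infty)$.
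\end{definition}

By the standard regeneration argument \cite{LPP96,DKL}, all $\tau_k$ are finite. The pieces of the path between consecutive regenerations, seen from their starting points, are i.i.d.\ with the law of $(X_n)_{n\le\tau_1}$ under $\bar\p$. Under $\bar\p$, the initial piece belongs to this i.i.d.\ sequence as well.

To compute escape probabilities, we run the walk in continuous time, with jump rates equal to the conductances. Attach to each vertex $w$ three independent clocks:
\begin{itemize}
\item an exponential variable $G_w$ with mean $a$;
\item the partial sums $\Gamma_w(n)$, $n\ge0$, of standard exponential variables, with $\Gamma_w(0)=0$;
\item a Poisson process $N_w$ with rate $1$.
\end{itemize}
For $w\ne o$, the walk jumps from $w^*$ to $w$ when its local time at $w^*$ reaches one of the values $G_w+\Gamma_w(n)$. It jumps from any $w\in T$ to $w^*$ when its local time at $w$ reaches a point of $N_w$. The same clocks define a walk on every subtree. This walk agrees with the trace of the original one for as long as that trace continues.

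Let $M_w$ be the total local time at $w$ of the walk on $T(w)$ started at $w$. Let $Z_w$ be the total local time at $w^*$ of the walk on $T^*(w)$ started at $w^*$. Both are finite by transience. The second walk returns from $w$ to $w^*$ exactly $N_w(M_w)$ times. The first walk leaves $w$ for good as soon as it is lost below one of the children. Hence
\begin{equation}\label{rde}
Z_w=G_w+\Gamma_w(N_w(M_w)),\qquad M_w=\min_{w'\text{ child of }w}Z_{w'} .
\end{equation}
We drop the index for generic copies and write $Y_x=G+\Gamma(N(x))$, so that $Z=Y_M$. Put
\[
q(z)=\p(Z>z),\qquad F=q^d,\qquad \kappa=dq^{d-1},\qquad h=-\kappa'/\kappa .
\]
If $f_Z$ and $f$ are the densities of $Z$ and $M$, then $f=-F'=\kappa f_Z$ and $h=(d-1)f_Z/q$. On the space $C_b$ of bounded continuous functions on $[0,\infty)$, define
\begin{align*}
Q\psi(x)&=\E\,\psi(Y_x), & K\psi&=Q(\kappa\psi),\\
\tQ\psi(x)&=\E\,\psi\big(G+\Gamma(N(x)+1)\big), & \tK\psi&=\tQ(\kappa\psi).
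\end{align*}
We identify these operators with their kernels and write $\varphi K(z)=\int\varphi(x)K(x,z)\,\mathrm dx$. Then $fQ=f_Z$ and $fK=f$.

\begin{lem}[Escape times]\label{lem:q}
The functions $q$ and $1-q$ are smooth and log-concave on $(0,\infty)$. The functions $q$, $f_Z$ and $f_Z'$ decay exponentially, and
\[
0<h\le(d-1)\min\{\eps,\,1-1/d\}.
\]
Moreover,
\begin{equation}\label{fix}
q(z)=e^{-\eps z}+F\tQ(z).
\end{equation}
\end{lem}

We shall see that $K^n1(x)$ is the expected number of vertices $w$ in generation $n$ with the following property: once the descendants of $w$ are deleted, the walk spends time more than $x$ at $w$ before it escapes. The next lemma describes the limit of this count. Note that the bound \eqref{key} stays bounded as $\eps\to0$.

\begin{lem}[Indirect escape]\label{lem:m}
There is a positive function $m\in C_b$ with $Km=m$ and $\int fm=1$ such that, for all $\psi\in C_b$,
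\begin{equation}\label{gap}
\Big\|K^n\psi-m\int f\psi\Big\|_\infty+\|\tK^n\psi\|_\infty\le Ce^{-cn}\|\psi\|_\infty .
\end{equation}
The function $m$ is smooth, decreasing, log-concave and convex, and it decays exponentially together with its derivatives. With $s=\sup(h-m'/m)$,
\begin{equation}\label{key}
(1+s)\int z\,h(z)f(z)m(z)\,\mathrm dz\le(d-1)(1+\eps).
\end{equation}
\end{lem}

We set $R=R(a)=m(0)$. Since $m$ is decreasing and $\int fm=1$, we have $R\ge1$.

\begin{proposition}[Formula for the speed]\label{prop:speed}
We have
\[
v(a)=\frac{d-1}{d+1+2(a-1)R(a)} .
\]
\end{proposition}

Theorem~\ref{thm:mono} thus asks for a lower bound on the derivative of $R$. This requires two more lemmas.

\begin{lem}[Differentiability]\label{lem:diff}
Near each $a>1$, the map $a\mapsto q$ is $C^1$ in the norm $\sup_z e^{cz}|\psi(z)|$ for some $c>0$, and the map $a\mapsto m$ is $C^1$ in $C_b$.
\end{lem}

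\begin{lem}[Shape of the kernels]\label{lem:shape}
Let $j\ge1$. The function $K^j(0,\cdot)/f$ is decreasing. For $z>0$, put
\[
\Psi_j(x,z)=-\frac{x\,\partial_x\tK^j(x,z)}{K^j(x,z)} .
\]
There is $x_0\in[0,z]$ such that $\Psi_j(\cdot,z)$ is nonpositive on $[0,x_0]$, and nonnegative and increasing on $[x_0,\infty)$.
\end{lem}

\section{Proofs of auxiliary results}

\subsection{Properties of the operator $Q$}\label{sec:Q}

Let $\psi$ and $\psi'$ be bounded and continuous. Then
\begin{align}
(Q\psi)'&=\tQ\psi-Q\psi=\tQ\psi',\label{der}\\
Q(z\psi')(x)&=\E[G\psi'(Y_x)]+x(Q\psi)'(x)+x(Q\psi)''(x).\label{scale}
\end{align}
In \eqref{der}, the first equality comes from differentiating the Poisson weights. The second is integration by parts in the additional exponential variable. For \eqref{scale}, size-biasing gives
\[
\E[\Gamma(N(x))\psi'(Y_x)]=x\,\E\,\psi'\big(G+\Gamma(N(x)+2)\big)=x\big(\tQ\psi'+(\tQ\psi')'\big)(x).
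\]

Let $p_n(x)=e^{-x}x^n/n!$. For sequences $\alpha$ and functions $\psi$, define
\[
\sP\alpha=\sum_{n\ge0}\alpha_np_n,\quad
(\sH\alpha)_n=\sum_{l\ge n}\eps(1-\eps)^{l-n}\alpha_l,\quad
(\sT\psi)_l=\int p_l\psi,\quad
(\sigma\alpha)_n=\alpha_{n+1}.
\]
The variable $G$ is a sum of $1+J$ standard exponential variables, where $\p(J=l)=\eps(1-\eps)^l$. Since $\Gamma(l+1)$ has density $p_l$, we obtain
\begin{equation}\label{factor}
Q=\sP\sH\sT,\qquad \tQ=\sP\sigma\sH\sT .
\end{equation}

The kernels of $\sP,\sH,\sT$ are totally positive of order two, that is, all their $2\times2$ minors are nonnegative. This property is preserved by composition. It has the following classical consequences \cite{Kar}, for $\mathsf A\in\{\sP,\sH,\sT\}$.
\begin{itemize}
\item[(A)] If $\psi_2>0$ and $\psi_1/\psi_2$ is monotone, then $\mathsf A\psi_1/\mathsf A\psi_2$ is monotone in the same direction.
\item[(B)] $\mathsf A$ preserves positivity and log-concavity.
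\end{itemize}
We only need (B) for bounded sequences, and for smooth bounded functions with bounded derivative. For $\sP$ and $\sT$ it then follows from (A), because $(\sP\alpha)'=\sP\sigma\alpha$ and $(\sT\psi)_{l}-(\sT\psi)_{l-1}=(\sT\psi')_l$. For $\sH$, the ratio $\sH\alpha/\alpha$ is decreasing and $(1-\eps)\sigma\sH\alpha=\sH\alpha-\eps\alpha$.

\subsection{Proof of Lemma~\ref{lem:q}}

Let $\alpha$ be the law of $N(M)+J$. Then $f_Z=\sP\alpha>0$ and $q=\sP\bar\alpha$, where $\bar\alpha_l=\sum_{i\ge l}\alpha_i$. So both functions are smooth, and $|f_Z'|\le q$. Conditioning on $\Gamma(N(M))$ gives
\[
f_Z(z)=\eps\,\p\big(\Gamma(N(M))\le z<Z\big)\le\eps q(z).
\]

Let $M^{(k)}$ and $Z^{(k)}$ be the local times obtained by stopping the walks $k$ generations below their starting points. They increase to $M$ and $Z$. As in \eqref{rde}, we have $M^{(0)}=0$ and $Z^{(k)}=Y_{M^{(k-1)}}$, and $M^{(k)}$ is the minimum of $d$ independent copies of $Z^{(k)}$.

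The variable $Z^{(1)}=G$ has a log-concave density. Suppose that $Z^{(k)}$ has one. Then its tail is log-concave, and so is the density of $M^{(k)}$. By (B), the law of $N(M^{(k)})$ is log-concave. Convolution with the law of $J$ preserves this property, and by (B) again $Z^{(k+1)}$ has a log-concave density. Thus the tail and the distribution function of every $Z^{(k)}$ are log-concave, and the same holds in the limit. In particular, $q$ decays exponentially.

Let $b=\lim_{z\to\infty}f_Z/q=\sup f_Z/q$. Then $M$ stochastically dominates an exponential variable with rate $db$. Hence $\Gamma(N(M)+1)$ dominates an exponential variable with rate $db/(1+db)$, and so does $Z$. This forces $b\le db/(1+db)$, that is, $b\le1-1/d$.

Finally, $\partial_x\p(Y_x>z)=\tQ(x,z)$ and $\p(Y_0>z)=e^{-\eps z}$. Integrating over $x\in(0,M)$ and taking expectations gives \eqref{fix}. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:m}}

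\subsubsection{Convergence of $K^n$}
In the expansion $K\psi=\sum_np_n\,\E(\kappa\psi)(G+\Gamma(n))$, the $n$-th coefficient is at most $Ce^{-cn}\|\psi\|_\infty$ in absolute value. Hence $K$ is compact on $C_b$, and $K\psi$ and each of its derivatives are bounded by $Ce^{-cx}\|\psi\|_\infty$. The same holds for $\tK$.

Since $fK=f$, compactness shows that $1$ is an eigenvalue of $K$. Suppose that $K\psi=\lambda\psi$ with $\psi\ne0$ and $|\lambda|\ge1$. Then
\[
|\lambda|\int f|\psi|=\int f|K\psi|\le\int fK|\psi|=\int f|\psi| .
\]
As the kernel is strictly positive, $\psi$ is a multiple of a positive function, and $\lambda=1$. So the eigenspace is spanned by some $m>0$, which we normalize by $\int fm=1$. There is no Jordan block, since $\int fm\ne0$. This proves the first bound in \eqref{gap}.

By (B), $K$ preserves the class of positive, decreasing, log-concave functions. Therefore $m=\lim K^n1$ belongs to this class.

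\subsubsection{Logarithmic derivatives and convexity}
Let $g=\kappa m$ and $\theta=-m'/m$. Then $m=Qg$, the function $g$ is log-concave, and $s=\sup(-g'/g)$. By \eqref{der},
\begin{equation}\label{tKm}
\tK m=\tQ g=m+m'=(1-\theta)m .
\end{equation}
In particular $\theta\le1$ and $s<\infty$. Since $g(y+t)\ge e^{-st}g(y)$, we have $\tQ g\ge Qg/(1+s)$, so $\theta\le s/(1+s)$. Hence $s^2/(1+s)\le\sup h$, and Lemma~\ref{lem:q} gives
\begin{equation}\label{sbound}
as^2\le(d-1)(1+s),\qquad s\le d-1 .
\end{equation}

Put $\bar g(y)=\E g(y+G)$, so that $\bar g'=\eps(\bar g-g)$. The ratio $\bar g/g$ is decreasing, so $\bar g$ is log-concave. We have $\bar g(0)=m(0)$ and $g(0)=d\,m(0)$, so that $\bar g(y)\le m(0)e^{-(d-1)\eps y}$. Since $\tQ g(0)=\E\bar g(\Gamma(1))$, equation \eqref{tKm} yields
\[
\theta\ge\theta(0)\ge\frac{(d-1)\eps}{1+(d-1)\eps}\ge\frac{(d-1)\eps}{\eps+d-1}\ge\frac{\eps s}{\eps+s}.
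\]
The third inequality is equivalent to $(d-2)(1-\eps)\ge0$, and the last one uses $s\le d-1$. As $\bar g\ge\eps g/(\eps+s)$, it follows that
\[
\bar g''=\eps\big(-g'-\eps(g-\bar g)\big)\ge\eps g\Big(\theta-\frac{\eps s}{\eps+s}\Big)\ge0 .
\]
So the sequence $\alpha_n=\E\bar g(\Gamma(n))$ is convex, and $m=\sP\alpha$ is convex.

\subsubsection{Decay of $\tK^n$}
On decreasing functions we have $\tQ\le Q$. By induction, $\tK^n1\le K^n1$. Suppose that $\tK\psi=\lambda\psi$ with $|\lambda|\ge1$ and $\|\psi\|_\infty\le1$. Then $|\psi|\le K^n1$ for all $n$, so $|\psi|\le m$. By \eqref{tKm}, $|\psi|\le\tK^nm\le(1-\theta(0))^nm$, and thus $\psi=0$. The compact operator $\tK$ therefore has spectral radius less than $1$, which completes the proof of \eqref{gap}.

\subsubsection{The uniform bound}
Apply \eqref{scale} to $g$ and integrate against $f$. Since $fQ=f_Z$ and $f_Zg'=f(m'-hm)$, we get
\[
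\int zhfm+\int xfm''=-\E[Gg'(Z)]=\E[(1-\eps G)g(Z)].
\]
The last step is integration by parts in $G$. We have $\E g(Z)=1$. For each $y$, the probability density proportional to $e^{-\eps t}g(y+t)$ dominates the exponential law with rate $\eps+s$. Hence $\E[Gg(Z)]\ge1/(\eps+s)$. As $m''\ge0$, we obtain $\int zhfm\le as/(1+as)$. Finally, by \eqref{sbound},
\[
(1+s)\frac{as}{1+as}\le\frac{as+(d-1)(1+s)}{1+as}\le(d-1)\Big(1+\frac s{1+as}\Big)\le(d-1)(1+\eps).
\]
\hfill$\Box$

\subsection{Proof of Proposition~\ref{prop:speed}}

\subsubsection{Counting along ancestral lines}
Let $w=w_0,w_1,\dots,w_n=o$ be the ancestral line of a vertex in generation $n\ge1$. For $x\ge0$, set $\ell_0=x$ and
\[
\ell_{k+1}=G_{w_k}+\Gamma_{w_k}(N_{w_k}(\ell_k)),\qquad 0\le k<n .
\]
For the walk on this line, $\ell_k$ is the local time at $w_k$ at the moment when the local time at $w$ starts to exceed $x$. The sequence $(\ell_k)$ is a Markov chain with kernel $Q$.

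The walk on the whole tree reaches this moment before $\eta_*$ if and only if the following conditions hold:
\begin{itemize}
\item there is no indirect escape, that is, $Z_{w'}>\ell_k$ for $1\le k\le n$ and for the $d-1$ children $w'$ of $w_k$ off the line;
\item there is no escape below $w$, that is, $M_w>x$;
\item there is no jump to $o^*$, that is, $N_o(\ell_n)=0$.
\end{itemize}
Given $(\ell_k)$, these conditions are independent. Let $e(z)=e^{-z}$. Summing over the $d^n$ choices of $w$ gives
\begin{equation}\label{count}
\sum_{|w|=n}\p(\text{the local time at $w$ before $\eta_*$ exceeds }x)=F(x)\,K^ne(x).
\end{equation}
Since $\beta=\E e^{-M}$, we have $K^ne\to\beta m$ uniformly.

Let $B_n$ be the number of steps from generation $n$ to generation $n-1$ before $\eta_*$. Such steps occur at rate $1$ while the walk is in generation $n$. Hence
\begin{equation}\label{Bn}
\E B_n=\int F\,K^ne\longrightarrow\beta\Lambda,\qquad\text{where }\Lambda=\int Fm .
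\end{equation}

\subsubsection{The renewal argument}
Let $D=|X_{\tau_1}|$, and let $B$ be the number of steps towards the root before $\tau_1$. Under $\bar\p$ we have $\tau_1=D+2B$. By \eqref{count} with $x=0$, the $\bar\p$-probability of a regeneration in generation $n$ is $K^ne(0)$. This tends to $\beta R>0$, so $\bar\E D<\infty$. By the renewal theorem, $\bar\E B_n\to\bar\E B/\bar\E D$, whether or not $\bar\E B$ is finite. Since $\beta\bar\E B_n\le\E B_n$, it is finite.

Suppose that the walk steps to a child of $o$, makes a finite excursion below this child and returns to $o$. With a fixed positive conditional probability, it then moves to another child and never comes back. In this case $\eta_*=\infty$, and the whole excursion takes place before $\tau_1$. The excursion is a copy of the walk up to $\eta_*$, so
\[
\sum_n\E[B_n;\eta_*<\infty]\le C\,\bar\E B<\infty .
\]
Thus $\E B_n-\beta\bar\E B_n\to0$, and \eqref{Bn} gives $\bar\E B/\bar\E D=\Lambda$. By the law of large numbers, $1/v=1+2\Lambda$.

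It remains to express $\Lambda$ through $R$. Multiplying \eqref{fix} by $\kappa$ gives $F\tK=d\cdot F-aK(0,\cdot)$. We integrate against $m$ and use \eqref{tKm}:
\[
d\Lambda-aR=\int F(m+m')=\Lambda+1-R .
\]
So $(d-1)\Lambda=1+(a-1)R$, and the formula follows. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:diff}}

Fix $a_0>1$. Choose $0<c<\min\{1/2,1/a_0\}$ such that $q=O(e^{-2cz})$ at $a_0$. Let $\mathcal B$ be the space of continuous functions with norm $\sup e^{cz}|\psi(z)|$, and set
\[
\Phi_a(\psi)(z)=e^{-z/a}+\psi^d\tQ(z).
\]
If $\varphi=O(e^{-2cx})$, then $(\sT\varphi)_n=O((1+2c)^{-n})$. To obtain $\varphi\tQ$, we convolve this sequence with the law of $1+J$ and apply $\sP$. Both $(1+2c)^{-1}$ and $1-\eps$ are smaller than $1-c$, and $\sP$ maps $((1-c)^n)_n$ to $e^{-cz}$. It follows that $(a,\psi)\mapsto\Phi_a(\psi)$ is a $C^1$ map into $\mathcal B$, for $a$ near $a_0$.

Its derivative in $\psi$ at $(a_0,q)$ is $L\psi=(\kappa\psi)\tQ$, and $L^j\psi=(\kappa\psi)\tK^{j-1}\tQ$. We have $|\varphi\tK|\le\|\varphi\|_1\kappa$ and $\kappa=O(e^{-2cz})$. So by \eqref{gap}, the norm of $L^j$ on $\mathcal B$ decays exponentially. In an equivalent norm, $\Phi_a$ is therefore a contraction of a fixed small ball around $q$, for all $a$ near $a_0$. Its fixed point in this ball is $C^1$ in $a$ by the implicit function theorem.

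To identify the fixed point, note that $\Phi_a^k(0)$ is the tail of $Z^{(k)}$. For $a=a_0$, these tails converge to $q$ in $\mathcal B$, by Dini's theorem and the bound $O(e^{-2cz})$. So for some $k$ and all $a$ near $a_0$, the function $\Phi_a^k(0)$ lies in the ball. Further iterates converge to the fixed point, which is thus the tail of $Z$ for the parameter $a$.

Consequently, $K$ is $C^1$ in $a$ in the operator norm of $C_b$. So is the spectral projection for its simple isolated eigenvalue $1$, and this projection maps $1$ to $m$. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:shape}}

The kernel $K^j$ is totally positive of order two. Hence
\[
\frac{f(z)}{K^j(0,z)}=\int f(x)\frac{K^j(x,z)}{K^j(0,z)}\,\mathrm dx
\]
is increasing in $z$, which is the first claim.

Fix $z>0$ and let $S=\sP\sT$. Up to constant factors, the functions $K^j(\cdot,z)$, $\tK^j(\cdot,z)$ and $S^j(\cdot,z)$ are obtained as follows. We start with $\alpha_l=\tilde\alpha_l=\alpha^0_l=p_l(z)$ and alternate the two steps
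\begin{align}
(\psi,\tilde\psi,\psi^0)&=(\sP\sH\alpha,\ \sP\sigma\sH\tilde\alpha,\ \sP\alpha^0),\label{step1}\\
(\alpha,\tilde\alpha,\alpha^0)&=(\sT(\kappa\psi),\ \sT(\kappa\tilde\psi),\ \sT\psi^0).\label{step2}
\end{align}
By (B), all these sequences and functions are positive and log-concave.

\subsubsection{The ratio $x\tilde\psi/\psi$ is increasing}
We prove this by induction, together with the claim that $l\tilde\alpha_l/\alpha_l$ is increasing. The latter holds at the start.

For \eqref{step1}, let $L_n$ have law proportional to $(1-\eps)^l\alpha_l$ on $\{l\ge n\}$. Then
\[
\frac{n(\sH\tilde\alpha)_n}{(\sH\alpha)_n}=\E\Big[\frac n{L_n}\cdot\frac{L_n\tilde\alpha_{L_n}}{\alpha_{L_n}}\Big],\qquad n\ge1 .
\]
Stochastically, $L_n\le L_{n+1}\le L_n+1$, where the second inequality uses the log-concavity of $\alpha$. Under the quantile coupling, both inequalities hold almost surely. Since $L_n\ge n$, both factors in the expectation increase from $n$ to $n+1$. So the left side is increasing in $n\ge0$. As $xp_n=(n+1)p_{n+1}$, we have $x\tilde\psi=\sum_n n(\sH\tilde\alpha)_np_n$. By (A), the ratio $x\tilde\psi/\psi$ is increasing.

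For \eqref{step2} and $l\ge1$, we have
\[
\frac{l\tilde\alpha_l}{\alpha_l}=\frac{\sT(x\kappa\tilde\psi)_{l-1}}{\sT(\kappa\psi)_{l-1}}\cdot\frac{\alpha_{l-1}}{\alpha_l}.
\]
The first factor is increasing by (A), and the second by log-concavity.

\subsubsection{The function $\tilde\psi$ is decreasing on $[z,\infty)$}
The ratios $\tilde\alpha/\alpha^0$ and $\tilde\psi/\psi^0$ are decreasing. This follows from (A) by induction, since $\sigma\sH\tilde\alpha/\tilde\alpha$ is decreasing by log-concavity, and $\kappa$ is decreasing.

We have $S(x,z)=e^{-x-z}I_0(2\sqrt{xz})$, where $I_0$ is the modified Bessel function. Since $I_0'\le I_0$, this is decreasing in $x$ for $x\ge z$. Moreover, $S^j$ maps $e^{-tz}$ to $(1+jt)^{-1}e^{-tx/(1+jt)}$, which shows that $S^j(x,z)=j^{-1}S(x/j,z/j)$. So $\psi^0$ is decreasing on $[z,\infty)$, and hence so is $\tilde\psi$.

To conclude, let $x_0=\inf\{x:\tilde\psi'(x)\le0\}\le z$ and write
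\[
\Psi_j(x,z)=\frac{x\tilde\psi(x)}{\psi(x)}\cdot\frac{-\tilde\psi'(x)}{\tilde\psi(x)} .
\]
Both factors are increasing. The first is nonnegative and vanishes at $0$. The second is negative before $x_0$ and nonnegative from $x_0$ on. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:mono}}

We will show that
\begin{equation}\label{goal}
aR'(a)\ge-(1+\eps)R(a).
\end{equation}
This implies
\[
\frac{\mathrm d}{\mathrm da}\big[(a-1)R\big]\ge R\Big(1-\frac{a^2-1}{a^2}\Big)\ge\frac1{a^2}.
\]
The theorem then follows from Proposition~\ref{prop:speed} and Lemma~\ref{lem:diff}. The proposition also gives $v(a)<v(1)$ for $a>1$.

In a first step, we record two expansions. Let $A=-m'$. By \eqref{der} we have $A=\tK(hm+A)$, and by \eqref{tKm} we have $m-\tK m=A$. In view of \eqref{gap},
\begin{equation}\label{series}
A=\sum_{j\ge1}\tK^j(hm),\qquad m=\sum_{j\ge0}\tK^jA .
\end{equation}
We also define
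\[
\nu=\sum_{k\ge1}\big(K^k(0,\cdot)-Rf\big),\qquad u=\nu/f .
\]
By \eqref{gap} and $K(x,z)\le\kappa(z)$, the series converges and $|\nu|\le C\kappa$. The function $u$ is decreasing by Lemma~\ref{lem:shape}. Telescoping gives
\begin{equation}\label{poisson}
\nu-\nu K^j+jRf=\sum_{k=1}^jK^k(0,\cdot)\ge0 .
\end{equation}

\subsection{A formula for the derivative}

We claim that
\begin{equation}\label{formula}
aR'=\sum_{j\ge1}\iint f(x)K^j(x,z)\Psi_j(x,z)\,\big(jR+u(z)-u(x)\big)\,h(z)m(z)\,\mathrm dx\,\mathrm dz .
\end{equation}

For a function $\psi$ of $x$ which may depend on $a$, let $\psi^\circ=a\partial_a\psi+x\psi'$. This is the derivative in $\log a$ at fixed $x/a$. Put $\varphi=F^\circ=\kappa q^\circ$. Since $G/a$ does not depend on $a$, equation \eqref{scale} gives
\begin{equation}\label{comm}
(Q\psi)^\circ=Q(\psi^\circ)-x(Q\psi)'' .
\end{equation}
From $\E\psi(M)=\psi(0)+\int F\psi'$ we get
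\begin{equation}\label{transport}
a\partial_a\,\E\psi(M)=\E\psi^\circ(M)+\int\varphi\psi' .
\end{equation}
The same holds for $Z$, with $q^\circ$ in place of $\varphi$. All differentiations are justified by Lemma~\ref{lem:diff}.

Take $\psi(z)=\psi_0(z/a)$ with $\psi_0$ smooth and compactly supported, so that $\psi^\circ=0$. We differentiate $\E\psi(Z)=\E Q\psi(M)$ and obtain
\[
\int q^\circ\psi'=\int\varphi(Q\psi)'-\int xf(Q\psi)''=\int(\varphi+\varphi_0)\tQ\psi',\qquad\text{where }\varphi_0=(xf)' .
\]
Hence $\varphi=(\varphi+\varphi_0)\tK$. It follows that $\varphi=\sum_{j\ge1}\varphi_j$, where
\begin{equation}\label{phij}
\varphi_j(z)=\varphi_0\tK^j(z)=\int f(x)K^j(x,z)\Psi_j(x,z)\,\mathrm dx .
\end{equation}

Next we differentiate $m=Q(\kappa m)$. Since $\kappa^\circ/\kappa=h\varphi/f$, equation \eqref{comm} gives
\[
m^\circ=K\chi-xm'',\qquad\text{where }\chi=m^\circ+hm\varphi/f .
\]
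The function $\kappa\chi$ is bounded and integrable. We integrate \eqref{poisson} with $j=1$ against $\chi$:
\[
aR'=m^\circ(0)=K\chi(0)=R\int f\chi+\int\nu(\chi-K\chi).
\]
Applying \eqref{transport} to $\E m(M)=1$ shows that $\int fm^\circ=\int\varphi A$. Therefore
\[
aR'=R\int\varphi(A+hm)+\int\varphi\,u\,hm+\int xf\,u\,A' .
\]
By \eqref{series}, the first integral equals $\sum_jj\int\varphi_jhm$. We insert \eqref{phij} into the first two terms and the series for $A$ into the third. This gives \eqref{formula}.

The sums and integrals converge absolutely. Indeed, $\nu$ decays exponentially, $\kappa h|u|\le Cq^{d-2}$ is bounded, and \eqref{gap} applies. The derivative in $x$ only replaces the first factor $\tQ$ of $\tK^j$ by a difference of two Markov kernels.

\subsection{The lower bound}

Fix $j\ge1$ and $z>0$. Let $V$ be a random variable with density $f(x)K^j(x,z)/f(z)$, and write $\Psi=\Psi_j(\cdot,z)$. By \eqref{phij}, the mean $\bar\Psi=\E\Psi(V)$ equals $\varphi_j(z)/f(z)$. The integral over $x$ in \eqref{formula} is $f(z)h(z)m(z)$ times
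\[
I=\E\big[\Psi(V)\big(jR+u(z)-u(V)\big)\big].
\]

Suppose first that $\bar\Psi\ge0$. By Lemma~\ref{lem:shape}, the function $\Psi-\bar\Psi$ changes sign at most once, from negative to positive. Its covariance with the increasing function $-u$ is therefore nonnegative. Using \eqref{poisson}, we get
\[
I\ge\bar\Psi\,\big(jR+u(z)-\E u(V)\big)\ge0 .
\]

Suppose now that $\bar\Psi<0$, and take $x_0\le z$ from Lemma~\ref{lem:shape}. Then $\Psi(V)(u(x_0)-u(V))\ge0$ and $u(z)\le u(x_0)$. Hence
\[
I\ge\bar\Psi\,\big(jR+u(z)-u(x_0)\big)\ge jR\,\bar\Psi .
\]

In both cases $f(z)I\ge-jR\,\varphi_j^-(z)$, where $\varphi_j^-$ is the negative part. By positivity of $\tK$, we have $\varphi_j^-\le\varphi_1^-\tK^{j-1}$. By \eqref{series},
\[
\sum_{j\ge1}j\tK^{j-1}(hm)=hm+A+m\le(1+s)m .
\]
So \eqref{formula} gives
\begin{equation}\label{almost}
aR'\ge-R(1+s)\int\varphi_1^-m .
\end{equation}

It remains to bound $\varphi_1^-$. With $f_G$ the density of $G$, we have
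\[
\varphi_0\tQ=zf_Z'+f_Z*f_G ,
\]
since both sides have the Laplace transform $t\,\E[Me^{-tM/(1+t)}]/((1+t)^2(1+at))$. The log-concavity of $q$ gives $f_Z'\ge-f_Z^2/q$. Hence
\[
\varphi_1\ge\kappa zf_Z'\ge-\frac{zhf}{d-1}.
\]
Inserting this into \eqref{almost} and using \eqref{key}, we arrive at \eqref{goal}. \hfill$\Box$

\section{The speed for $\eps$ close to 0}

We now prove Theorem~\ref{thm:rate}. In this section, constants do not depend on $a$. Let $t_-:[0,y_*]\to[d-1,t_*]$ be the inverse of $\xi$ on its increasing branch. Integration by parts and the relation $2y_*t_*=1/(1+t_*)$ show that
\[
\gamma_d=\int_0^{y_*}t_-(y)\,\mathrm dy>0 .
\]
By Proposition~\ref{prop:speed}, it suffices to prove
\begin{equation}\label{rategoal}
\frac1R=\frac{\E\,m(M)}{m(0)}=e^{-\gamma_da+o(a)} .
\end{equation}
We deduce this from the next two lemmas.

\begin{lem}\label{lem:front}
As $a\to\infty$, we have $M/a^2\to y_*$ in probability. For $0\le y<y_*$,
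\[
\frac1a\log\frac{m(a^2y)}{m(0)}\longrightarrow-\int_0^yt_- .
\]
\end{lem}

\begin{lem}\label{lem:tail}
For $0<y<y_*$,
\[
\limsup_{a\to\infty}\frac1a\log\p(M\le a^2y)\le-\int_y^{y_*}t_- .
\]
\end{lem}

All three proofs use the following limit. For $x=a^2y$ and $t\ge0$,
\begin{equation}\label{laplace}
\E e^{-t(Y_x-x)/a}=\frac1{1+t}\exp\Big(\frac{yt^2}{1+\eps t}\Big).
\end{equation}
Moreover, $(Y_x-x)/a$ converges in law to $\mathcal E+\sqrt{2y}\,\mathcal N$, locally uniformly in $y>0$. Here $\mathcal E$ and $\mathcal N$ are independent standard exponential and standard normal variables. As before, $g=\kappa m$.

For the upper bound in \eqref{rategoal}, divide $[0,y_*]$ into $n$ intervals of length $\delta$, with endpoints $y_i=i\delta$. Since $m$ is decreasing,
\[
\E\,m(M)\le\sum_{i=0}^{n-2}m(a^2y_i)\,\p(M\le a^2y_{i+1})+m(a^2y_{n-1}).
\]
By the two lemmas, each term is at most $m(0)\exp(-(\gamma_d-t_*\delta)a+o(a))$.

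For the lower bound, let $\bar x$ be the median of $M$. Then $\bar x/a^2\to y_*$, and $\kappa\ge d/2\ge1$ on $[0,\bar x]$. For large $a$ and $a^2y_*/2\le x\le\bar x$,
\[
m(x)=\E g(Y_x)\ge\p(Y_x\le x-a)\,g(x-a)\ge c\,m(x-a).
\]
Iterating this gives $\E\,m(M)\ge m(\bar x)/2\ge e^{-C\delta a}m(a^2(y_*-\delta))$. We apply Lemma~\ref{lem:front} and let $\delta\to0$ in both bounds. This proves \eqref{rategoal}. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:front}}

Let $W_z=\sup\{x:Y_x\le z\}$, with $\sup\emptyset=0$. Then
\begin{equation}\label{inverse}
q(z)=\E\,q(W_z)^d .
\end{equation}
For $z=a^2y$ with $y>0$, the variable $(W_z-z)/a$ converges in law to $-\mathcal E+\sqrt{2y}\,\mathcal N$.

The function $t_a(y)=-a(g'/g)(a^2y)$ is increasing, and $y\mapsto q(a^2y)$ is decreasing. By Helly's theorem, we may pass to a subsequence along which both converge pointwise. Denote the limits by $t(y)\in[0,\infty]$ and $q_\infty(y)$. By \eqref{inverse}, $q_\infty=q_\infty^d$ at continuity points. So there is $y_0\in[0,\infty]$ such that $q_\infty=1$ on $(0,y_0)$ and $q_\infty=0$ on $(y_0,\infty)$.

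We write the equation $m=Qg$ as
\begin{equation}\label{local}
\frac1{\kappa(x)}=\E\Big[\frac{g(Y_x)}{g(x)}\Big],\qquad x=a^2y .
\end{equation}
By log-concavity, the integrand is at most $\exp(-t_a(y)(Y_x-x)/a)$.

Let $y\in(0,y_0)$ be a continuity point of $t$. The left side of \eqref{local} tends to $1/d$. If $t(y)$ were infinite, the right side would diverge because of the event $\{Y_x\le x-a\}$. So $t(y)$ is finite, and $g(x+ar)/g(x)\to e^{-t(y)r}$ locally uniformly in $r$. By \eqref{laplace}, the integrands are bounded in $L^2$. Passing to the limit gives $\xi(t(y))=y$.

It follows that $y_0\le y_*$. Since $t$ is increasing, it cannot take a value on the decreasing branch of $\xi$ at such a point: the equation would then fail for larger $y$. Hence $t=t_-$ on $(0,y_0)$.

For the inequality $y_0\ge y_*$, note that \eqref{local} and \eqref{laplace} give, for all $a$ and $y\ge0$,
\begin{equation}\label{tangent}
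d\ge\kappa(a^2y)\ge(1+t_a(y))\,e^{-yt_a(y)^2}.
\end{equation}
So $t_a(0)\le d-1$, and $t_a(y)\ne t_*$ for $y<y_*$. By continuity, $t_a<t_*$ on $[0,y_*)$. Then \eqref{tangent} bounds $\kappa(a^2y)$ away from zero on this interval, and thus $y_0\ge y_*$.

The limits do not depend on the subsequence, so $M/a^2\to y_*$ in probability. Finally,
\[
\frac1a\log\frac{g(a^2y)}{g(0)}=-\int_0^yt_a ,
\]
and $\log(g/m)=\log\kappa$ is bounded on $[0,a^2y_*)$. Bounded convergence completes the proof. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:tail}}

Let $p=1-q$ and $\hat t_a(y)=a(p'/p)(a^2y)$. By Lemma~\ref{lem:q}, $\hat t_a$ is decreasing. We pass to a subsequence along which it converges pointwise to a limit $\hat t$ with values in $[0,\infty]$. Since $1-q^d\ge\kappa p$, equation \eqref{inverse} gives
\[
1\ge\E\Big[\kappa(W_z)\frac{p(W_z)}{p(z)}\Big],\qquad z=a^2y .
\]
Let $y\in(0,y_*)$ be a continuity point at which $\hat t$ is finite. By Lemma~\ref{lem:front}, $\kappa(W_z)\to d$ in probability. Fatou's lemma yields
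\[
1\ge\frac{d\,e^{y\hat t(y)^2}}{1+\hat t(y)},
\]
and hence $\hat t(y)\ge t_-(y)$. Thus $\hat t\ge t_-$ almost everywhere on $(0,y_*)$. Since
\[
\p(M\le a^2y)\le d\,p(a^2y)\le d\exp\Big(-a\int_y^{y_*}\hat t_a\Big),
\]
another application of Fatou's lemma proves the claim. \hfill$\Box$

\end{document}
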